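\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{pr}[subsection]{Proposition}
\newtheorem{lm}[subsection]{Lemma}
\numberwithin{equation}{subsection}

\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\R{\mathbf R}
\def\C{\mathbf C}
\def\P{\mathbf P}
\def\F{\mathbf F}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\hw}{hw}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stiefel-Whitney classes of a variety of even dimension]
{The Stiefel-Whitney classes and the cup-product\\
of a variety of even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The determinant of the middle $\ell$-adic cohomology of a variety of even
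dimension is the first of its Stiefel-Whitney classes. We compute the total
Stiefel-Whitney class of the cohomology from the de Rham cup-product, for smooth
projective varieties in characteristic $\neq2$ and for smooth proper varieties in
characteristic $0$. In degrees one and two we prove the formula for every smooth
proper variety in characteristic $\ne2$. This settles a conjecture of T.~Saito.
\end{abstract}

\maketitle

Throughout, $k$ is a field of characteristic $\ne2$ with absolute Galois group
$\Gamma_k$, and $\ell$ is a prime invertible in $k$. We write
$H^i(k)=H^i(\Gamma_k,\Z/2)$. The class of $a\in k^\times$ in $H^1(k)$ is $\{a\}$,
and we put $\{a,b\}=\{a\}\{b\}$ and $\rho=\{-1\}$.

Let $X$ be a proper smooth $k$-scheme of pure dimension $n=2m$, and put
$H^i=H^i(X_{\bar k},\Q_\ell(m))$. The orthogonal representation $V=H^n$ has a total
Stiefel-Whitney class
$$\sw(V)=1+\sw_1(V)+\sw_2(V)+\cdots,\qquad \sw_i(V)\in H^i(k),$$
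with $\sw_1(V)=\det V$. For a hypersurface $f=0$ of degree $d$, T.~Saito \cite{S2}
proved that $\sw_1(V)=\{\varepsilon(n,d)\disc_d(f)\}$, where $\disc_d$ is the
divided discriminant and $\varepsilon(n,d)$ is an explicit sign. We extend this
computation to all the classes $\sw_i$ and to general $X$.

Give $H^i\oplus H^{2n-i}$ the hyperbolic form, for $i<n$, and put
$$\sw(X)=\sw(V)\cdot\prod_{i<n}\sw(H^i\oplus H^{2n-i})^{(-1)^i}.$$
Let $d_X$ be the determinant of the cup-product form on $H^n_{dR}(X/k)$. Let $q(X)$
be the virtual quadratic form which is Witt equivalent to $(-1)^m$ times this form
and whose rank is the Euler characteristic of $X$. Its total Hasse-Witt class is
written $\hw(q(X))$. Finally, let $c_\ell\in H^2(k)$ be the obstruction to taking a
square root of the $\ell$-adic cyclotomic character, and put
$\eta(X)=\sum_{p<m}(-1)^p(m-p)\chi(X,\Omega^p_X)$.
Our result is the following (Theorems \ref{thmall} and \ref{thmproper}).

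\smallskip

\noindent{\bf Theorem}. {\it The equality
$$\sw(X)=\hw(q(X))\cdot\bigl(1+\{2,d_X\}+\eta(X)(c_\ell+\rho^2)\bigr)$$
holds in all degrees if $X$ is projective or if $k$ has characteristic $0$.
In degrees $1$ and $2$ it holds for every $X$.}

\smallskip

\noindent[For a hypersurface of degree invertible in $k$, this expresses every
$\sw_i(V)$ through the Jacobian ring of $f$; see \S\ref{sex}.]

\smallskip

The part of degree $1$ was proved for projective $X$ in \cite{S1}. Its explicit
form for hypersurfaces \cite{S2} was extended to complete intersections by Terakado
\cite{Te}, and its relation with the motivic Euler characteristic is studied in
\cite{PP}. The part of degree $2$ is Saito's conjecture
\cite[Conjecture 2.3 and Corollary 2.11]{S3}. He proved it for hypersurfaces when
$\ell>n+1$, for projective varieties over $\R$, over fields containing $\bar\Q$, and
over $p$-adic fields under assumptions on $p$ and on the reduction. For $n=0$ the
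theorem is due to Serre \cite{Se} in degree $2$ and to Kahn \cite{Ka} in all
degrees. The isometry class of $V$, without its Galois action, is determined in
\cite{Pa} for projective $X$. We do not prove the formula in degrees $>2$ for
non-projective varieties in positive characteristic.

The proof compares the two sides by induction on $n$. Their ratio is multiplicative
in the double point degenerations of Levine and Pandharipande \cite{LP}, and it is
trivial for projective bundles and quadrics (\S\S\ref{sdeg}, \ref{sall}). We show in
\S\ref{svan} that any invariant modulo $2$ with these properties vanishes. The
reason is that $\P(\Omega^1_X)$ is a divisor in the Hilbert square of $X$ whose class
is divisible by $2$, so no resolution of singularities is needed. This use of the
involution of $X\times X$ is inspired by Quillen's work on cobordism \cite{Qu};
compare \cite{Ha}. Non-projective varieties in positive characteristic are treated in
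\S\ref{sp}, using Drinfeld's theorem on independence of $\ell$ and a trace argument
for $\ell=2$.

\section{Characteristic classes}\label{scl}

\subsection{}\label{ssdef}
Let $\C_\ell$ be the completion of $\bar\Q_\ell$. For a profinite set $T$, let
$\C_\ell(T)$ be the ring of continuous functions $T\to\C_\ell$. The ring of germs at
any point of $T$ is strictly henselian. By compactness,
$H^i(\Spec\C_\ell(T),\Z/2)$ is therefore zero for $i>0$, and it is the group of
locally constant functions on $T$ for $i=0$. So for a profinite group $\Gamma$, the
simplicial scheme $\Spec\C_\ell(\Gamma^\bullet)$ has cohomology $H^*(\Gamma,\Z/2)$.
A continuous homomorphism $\Gamma\to G(\C_\ell)$ to a linear algebraic group thus
induces a map $H^*(BG,\Z/2)\to H^*(\Gamma,\Z/2)$.

Taking $G=O_N$ and $G=GL_N$, we obtain the class $\sw(V)$ of an orthogonal
representation and the mod $2$ Chern class $\bar c(W)=\sum\bar c_i(W)$ of any
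representation. Here $\bar c_i$ has degree $2i$. The class $\sw_2$ is the obstruction
to lifting to the Clifford double cover of $O_N$, as in \cite{S3}.

Since $BG$ has the cohomology of the classifying space of a maximal compact subgroup
of $G(\C)$, the usual identities hold. The class $\sw$ is multiplicative in
orthogonal sums, and $\bar c$ in exact sequences. Also
$\bar c(W^\vee)=\bar c(W)$ and
\begin{align}
\sw(V)&=\sw(W^\perp/W)\,\bar c(W)
&&\text{for $W\subset V$ stable and isotropic,}\label{eqiso}\\
\bar c(W\otimes L)&=\textstyle\sum_i\bar c_i(W)(1+\bar c_1(L))^{\dim W-i}
&&\text{for $\dim L=1$.}\label{eqtw}
\end{align}
The second formula extends to every $W$ in the Grothendieck group $R(\Gamma)$ of
continuous representations.

\begin{lm}\label{lmR}
The class $\sw(V)$ depends only on $[V]\in R(\Gamma)$.
\end{lm}

\begin{proof}
Let $W$ be a maximal stable isotropic subspace and put $V_0=W^\perp/W$. As $V_0$ has
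no stable isotropic subspace other than $0$, it is an orthogonal sum of pairwise
non-isomorphic irreducible representations. These are the self-dual irreducibles of
odd multiplicity in $V$, and the form on each of them is unique up to isometry. The
constituents of $W$ are then determined up to duality, and (\ref{eqiso}) applies.
\end{proof}

Hence $\sw$ is a homomorphism on the subgroup of $R(\Gamma)$ generated by the
orthogonal representations. We have $\sw(W+W^\vee)=\bar c(W)$ for every $W$, and
$\bar c=\sw^2$ on this subgroup.

\subsection{}
We have $c_\ell=\bar c_1(\Q_\ell(1))$. The classes $\rho$, $\{2\}$ and $c_\ell$ come
from the prime field. Since $H^i(\F_p)=0$ for $i\ge2$ and $H^i(\Q)=H^i(\R)$ for
$i\ge3$, we have
\begin{equation}
\rho c_\ell=\rho^3,\qquad c_\ell^2=\rho^4,\qquad \{2\}c_\ell=0.
\label{eqrel}
\end{equation}
Recall also that $\{a\}^2=\rho\{a\}$ and $\{2\}^2=\rho\{2\}=0$.

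The Hasse-Witt class is the homomorphism on the Grothendieck-Witt group $GW(k)$ given
by $\hw(\la a\ra)=1+\{a\}$. An element $x$ of even rank in the Witt group $W(k)$ has
a unique lift $\hat x\in GW(k)$ of rank $0$. We put
$$w(x)=\hw(\la2\ra\hat x).$$
Then $w(\la a\ra-1)=(1+\{2\})(1+\{2a\})=(1+\{a\})(1+\{2,a\})$, and therefore
\begin{equation}
w(x)=\hw(\hat x)\bigl(1+\{2\}\hw_1(\hat x)\bigr),\qquad w(x)^2=\hw(\hat x)^2.
\label{eqw}
\end{equation}

\subsection{}
From now on, a \emph{variety} is a proper smooth scheme of pure dimension over a
field. For a variety $X$ of dimension $n$ over $k$, put
\begin{gather*}
[X]=\textstyle\sum_i(-1)^i[H^i(X_{\bar k},\Q_\ell)]\in R(\Gamma_k),\\
e(X)=\textstyle\sum_p(-1)^p\chi(X,\Omega^p_X),\qquad
\sigma(X)=\sum_p\chi(X,\Omega^p_X).
\end{gather*}
The rank of $[X]$ is $e(X)$, and $[X]^\vee=[X](n)$. If $n$ is odd, $e(X)$ is even by
Serre duality.

Suppose that $n=2m$, so that $\sw(X)=\sw([X](m))$. Let $b(X)\in W(k)$ be the class of
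the cup-product on $H^m(X,\Omega^m_X)$. The trace is normalized to give the
intersection numbers of algebraic cycles. By the Hodge spectral sequence, $b(X)$ is
also the Witt class of $H^n_{dR}(X/k)$; see the proof of \cite[Lemma 2.12]{S3}. Put
\begin{align*}
x(X)&=(-1)^m(b(X)-\sigma(X))\in W(k),\\
a(X)&=\frac{e(X)-(-1)^m\sigma(X)}4
=\sum_{p<m,\ m-p\ {\rm odd}}(-1)^p\chi(X,\Omega^p_X).
\end{align*}
Serre duality gives the last equality and shows that $x(X)$ has even rank.

\begin{lm}\label{lmeq}
For a variety $X$ of even dimension, we have
$$w(x(X))(1+c_\ell)^{a(X)}
=\hw(q(X))\bigl(1+\{2,d_X\}+\eta(X)(c_\ell+\rho^2)\bigr).$$
\end{lm}

\begin{proof}
We omit $X$ from the notation. Comparing ranks and Witt classes gives
$\hat x=q-2a\la-1\ra-(e-2a)\la1\ra$. Thus $\hw(\hat x)=\hw(q)(1+\rho^2)^{-a}$, and
$\hw_1(\hat x)$ differs from $\{d_X\}$ by a multiple of $\rho$. By (\ref{eqrel}), the
class $\gamma=c_\ell+\rho^2$ is killed by $\rho$, $\{2\}$ and $\gamma$. In particular
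$1+c_\ell=(1+\rho^2)(1+\gamma)$. Since $a\equiv\eta\bmod2$, the lemma follows from
(\ref{eqw}).
\end{proof}

\subsection{}
The induction will involve odd dimensions too. We define the \emph{defect} of a
variety $X$ by
$$\Delta(X)=\begin{cases}
\sw(X)\,w(x(X))^{-1}(1+c_\ell)^{-a(X)}&\text{if $\dim X$ is even,}\\
\bar c([X])\,(1+c_\ell)^{-e(X)/2}&\text{if $\dim X$ is odd.}
\end{cases}$$
It lies in $1+\prod_{i>0}H^i(k)$ and commutes with extension of $k$. By Lemma
\ref{lmeq}, the formula of the introduction says that $\Delta(X)=1$.

\section{Degenerations}\label{sdeg}

\subsection{}
Put $F=k((t))$. A \emph{double point degeneration} is a regular scheme $\cX$, proper
and flat over $k[[t]]$, whose generic fiber is a variety $X$ over $F$ and whose closed
fiber is a divisor $Y=A+B$, with $A$ and $B$ smooth over $k$ and meeting
transversally in a smooth scheme $D$. We allow $A$, $B$ and $D$ to be empty or
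disconnected. Classes defined over $k$ are pulled back to $F$ without change of
notation.

\begin{pr}\label{prdeg}
{\rm 1.} We have $[X]=[A]+[B]-[D]-[D](-1)$ in $R(\Gamma_F)$.

{\rm 2.} If $\dim X=2m$, then $\sigma(X)=\sigma(A)+\sigma(B)$, and $b(X)=b(A)+b(B)$ in
$W(F)$.
\end{pr}

\begin{proof}
1. The non-zero sheaves of nearby cycles are $R^0\psi=\Q_{\ell,Y}$ and
$R^1\psi=\Q_{\ell,D}(-1)$ \cite[Expos\'e I, 3.3]{SGA7}. The class of the cohomology of
$Y$ is $[A]+[B]-[D]$.

2. Let $\omega^p$ be the locally free sheaf of relative logarithmic $p$-forms on
$\cX$. The sheaf $\omega^{2m}$ is the relative dualizing sheaf. Put
$\Omega^p_{A,c}=\Omega^p_A(\log D)(-D)$. We have the exact sequences
\begin{gather*}
0\to\Omega^p_{A,c}\to\omega^p|_Y\to\Omega^p_B(\log D)\to0,\\
0\to\Omega^p_{A,c}\to\Omega^p_A\to\Omega^p_D\to0,\\
0\to\Omega^p_B\to\Omega^p_B(\log D)\to\Omega^{p-1}_D\to0,
\end{gather*}
and those with $A$ and $B$ exchanged. They give
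$\chi(\Omega^p_X)=\chi(\Omega^p_A)+\chi(\Omega^p_B)-\chi(\Omega^p_D)
+\chi(\Omega^{p-1}_D)$. Summing over $p$ proves the formula for $\sigma$.

For a subspace $J$ of a non-degenerate quadratic space $H$, let $[J]$ be the Witt
class of $J/(J\cap J^\perp)$. Then $[H]=[J]+[J^\perp]$.

Put $M=H^m(\cX,\omega^m)$ and $H=H^m(Y,\omega^m|_Y)$. By Grothendieck duality,
$M/M_{\rm tors}$ is a unimodular lattice, and $M_{\rm tors}$ is dual to the torsion of
$H^{m+1}(\cX,\omega^m)$. Hence the codimension of $M/tM$ in $H$ is the dimension of
$M_{\rm tors}/tM_{\rm tors}$. These two subspaces of $H$ are orthogonal, so each is
the orthogonal complement of the other. Thus $H$ is Witt equivalent to the reduction
of $M/M_{\rm tors}$. A unimodular form over $k[[t]]$ is extended from its reduction,
so $b(X)=[H]$.

Let $I_A\subset H$ and $J_A\subset H^m(A,\Omega^m_A)$ be the images of
$H^m(A,\Omega^m_{A,c})$, and define $I_B$ and $J_B$ in the same way. The two forms
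induced on $H^m(A,\Omega^m_{A,c})$ agree, so $[I_A]=[J_A]$. The transpose of
$H^m(A,\Omega^m_{A,c})\to H$ is the restriction $H\to H^m(A,\Omega^m_A(\log D))$,
whose kernel is $I_B$. Hence $I_A^\perp=I_B$ and
$$b(X)=[J_A]+[J_B]=b(A)+b(B)-[J_A^\perp]-[J_B^\perp].$$
Since $J_A$ is the kernel of the restriction to $H^m(D,\Omega^m_D)$, the space
$J_A^\perp$ is the image of the Gysin map from $H^{m-1}(D,\Omega^{m-1}_D)$. By the
self-intersection formula, the form induced on the latter space is
$(y,z)\mapsto\int_Dc_1(N_{D/A})\,yz$. The same holds for $B$, and
$N_{D/A}\otimes N_{D/B}$ is trivial. Therefore $[J_A^\perp]+[J_B^\perp]=0$.
\end{proof}

\begin{lm}\label{lmPQ}
{\rm 1.} Let $P$ be the projective bundle of a vector bundle of rank $r+1$ on a
variety $Z$. Then $[P]=\sum_{j=0}^r[Z](-j)$. If $\dim P$ is even, the pair
$(b(P),\sigma(P))$ equals $(0,0)$ for odd $r$ and $(b(Z),\sigma(Z))$ for even $r$.

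{\rm 2.} For a smooth quadric $Q$ of dimension $n$, we have $\Delta(Q)=\Delta(\P^n)$.
\end{lm}

\begin{proof}
1. In $\ell$-adic and in Hodge cohomology, $H^*(P)=\bigoplus_{j\le r}H^*(Z)\xi^j$ with
$\xi=c_1(\cO(1))$. The sum of the terms with $j<r/2$ is isotropic, and its orthogonal
complement is the sum of those with $j\le r/2$.

2. For odd $n$ we have $[Q]=[\P^n]$. Let $n=2m$, and let $\chi_u$, with class $\{u\}$,
be the character by which $\Gamma_k$ permutes the two rulings. Then
$[Q](m)=[\P^n](m)+\chi_u$. Over a separable closure, the classes $l_1,l_2$ of the
rulings form a basis of $H^m(Q,\Omega^m_Q)$. The vectors $l_1+l_2$ and
$\sqrt u\,(l_1-l_2)$ are defined over $k$ and orthogonal, with squares $2$ and
$2(-1)^mu$. Also $\sigma(Q)=1+(-1)^m$. Hence $a(Q)=a(\P^n)$ and
$$x(Q)=(-1)^m(\la2\ra-1)+(\la2u\ra-1).$$
It follows that $w(x(Q))=1+\{u\}$, whereas $x(\P^n)=0$.
\end{proof}

\section{Vanishing of invariants}\label{svan}

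\subsection{}\label{ssinv}
Fix integers $n\ge0$ and $i\ge1$, and consider fields of a fixed characteristic
$\ne2$. Suppose that to each projective variety $X$ of dimension $n$ over such a
field $k$ we attach an element $\delta(X)\in H^i(k)$, compatibly with isomorphisms and
with extension of $k$. We assume:

\smallskip
(D) $\delta(X)=\delta(A)+\delta(B)$ for every projective double point degeneration;

(P) $\delta$ vanishes on $\P^n$, on smooth quadrics, and on the projective bundles of
vector bundles of rank $\ge2$.

\begin{pr}\label{prvan}
We have $\delta(X)=0$ for every $X$.
\end{pr}

The proof follows three lemmas. Centers of blow-ups are always smooth and nowhere
dense.

\begin{lm}\label{lmnode}
{\rm 1.} If $X'$ is a blow-up of $X$, then $\delta(X')=\delta(X)$.

{\rm 2.} Let $\cX$ be a regular scheme, projective and flat over $k[[t]]$, which is
smooth of relative dimension $n$ outside a $k$-rational point $y$ of the closed fiber.
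Assume that $t\in\mathfrak m_y^2$ and that its class $\phi$ modulo $\mathfrak m_y^3$
is a non-degenerate quadratic form. Then the residue of $\delta(\cX_F)$ in
$H^{i-1}(k)$ is zero.
\end{lm}

\begin{proof}
1. The deformation to the normal cone of the center degenerates $X$ to the union of
$X'$ and a projective bundle. Apply (D) and (P), noting that $H^i(k)\to H^i(F)$ is
injective.

2. Write $\delta(\cX_F)=\alpha+\{t\}\beta$ with $\alpha\in H^i(k)$ and
$\beta\in H^{i-1}(k)$. Let $u$ be an indeterminate. Make the base change
$k[[t]]\to k(u)[[s]]$ given by $t=us^2$, and blow up $y$. The result is a double point
degeneration. One component is the smooth quadric $\phi=us^2$. The other is
$A_{k(u)}$, where $A$ is the blow-up at $y$ of the closed fiber of $\cX$ and is defined
over $k$. So $\alpha+\{u\}\beta=\delta(A)$ in $H^i(k(u))$. Taking the residue at $u=0$
gives $\beta=0$.
\end{proof}

In the next two lemmas $k$ is infinite, so that general members of linear systems can
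be chosen over $k$.

\begin{lm}\label{lmPic}
Let $T$ be a projective variety of dimension $n+1$. There is a homomorphism
$\varphi_T\colon\Pic(T)\to H^i(k)$ such that $\varphi_T(\cO(A))=\delta(A)$ for every
smooth divisor $A\subset T$.
\end{lm}

\begin{proof}
Call a line bundle \emph{good} if it is a product of three very ample ones. Its
sections then generate the $2$-jets at any geometric point, and the $1$-jets at any two
distinct geometric points simultaneously.

Let $A$ and $B$ be smooth divisors meeting transversally, with $L=\cO(A+B)$ good. We
claim that a general $C\in|L|$ satisfies
\begin{equation}
\delta(C)=\delta(A)+\delta(B).
\label{eqABC}
\end{equation}
Let $s_0$ and $s$ be equations of $A+B$ and $C$. By Bertini's theorem, $C$ is smooth
and transversal to $A$, $B$ and $A\cap B$. Consider the function $s/s_0$ on
$T\smallsetminus(A\cup B)$. A degenerate critical point at a given point imposes $n+2$
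conditions on $s$. Two given critical points with the same value impose $2n+3$
conditions. As $s$ is general, the critical points are therefore non-degenerate and
have distinct values. In particular, they form an \'etale $k$-scheme which embeds in
$\mathbf A^1$.

The members $s=ts_0$ of the pencil, for $t\in\mathbf A^1$, are smooth along the base
locus. So over the completed local ring of any closed point of $\mathbf A^1$, the
pencil is either smooth or as in Lemma \ref{lmnode}.2. By that lemma, and by (D) with
one empty component, the invariant of the generic member has no residue on
$\mathbf A^1$. Hence it is a constant $\alpha\in H^i(k)\subset H^i(k(t))$
\cite[Part I, \S9]{GMS}. Applying (D) at $t=0$ gives $\alpha=\delta(C)$.

At $t=\infty$, put $z=1/t$ and consider the scheme $s_0=zs$ over $k[[z]]$. It is
regular outside $A\cap B\cap C$. Near this locus its equation is $y_1y_2=zy_3$, where
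$y_1,y_2,y_3$ are equations of $A,B,C$ and are part of a coordinate system on $T$.
Blow up the component $A$ of the closed fiber, whose ideal is $(y_1,z)$. The two
charts are
$$y_1=zv,\ \ y_3=vy_2\qquad\text{and}\qquad z=y_1v',\ \ y_2=v'y_3.$$
They show that we obtain a double point degeneration whose components are $B$ and the
blow-up of $A$ along $A\cap B\cap C$. By (D) and Lemma \ref{lmnode}.1, we get
$\alpha=\delta(A)+\delta(B)$. This proves (\ref{eqABC}).

Taking $B=\emptyset$, we see that all smooth members of $|L|$ have the same invariant
$\varphi_T(L)$ when $L$ is good. By (\ref{eqABC}), $\varphi_T$ is additive on the
semigroup of good bundles, so it extends to a homomorphism on $\Pic(T)$. Given any
smooth divisor $A$, choose a good $L$ such that $L(A)$ is good, and a general
$B\in|L|$. Then (\ref{eqABC}) reads $\varphi_T(L(A))=\delta(A)+\varphi_T(L)$.
\end{proof}

\begin{lm}\label{lmmult}
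For the projective varieties $P$ of dimension $n+r$, $r\ge0$, there are multilinear
maps $\Pic(P)^r\to H^i(k)$, written $(L_1,\dots,L_r)_P$, which equal $\delta(P)$ for
$r=0$ and have the following properties.

{\rm 1.} If $D\subset P$ is a smooth divisor, then
$(\cO(D),L_2,\dots,L_r)_P=(L_2,\dots,L_r)_D$.

{\rm 2.} If $g\colon P'\to P$ is a blow-up, then
$(g^*L_1,\dots,g^*L_r)_{P'}=(L_1,\dots,L_r)_P$.

{\rm 3.} If $P=\P(\mathcal E)$ for a vector bundle $\mathcal E$ of rank $r+1$ on $X$,
and each $L_j$ has degree $1$ on the fibers, then $(L_1,\dots,L_r)_P=\delta(X)$.
\end{lm}

\begin{proof}
For very ample $L_j$, choose smooth divisors $D_j\in|L_j|$ with normal crossings and
put $(L_1,\dots,L_r)_P=\delta(D_1\cap\dots\cap D_r)$. This equals $\varphi_T(L_j|_T)$
for $T=\bigcap_{h\ne j}D_h$. Any two choices can be joined to a general third one by
changing one divisor at a time, so the value is well defined. The same description
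shows that it is additive in each variable. Hence it extends to $\Pic(P)^r$.

1. We may assume that $L_2,\dots,L_r$ are very ample. Take general members $D_j$ and
put $T=D_2\cap\dots\cap D_r$. The two sides are $\varphi_T(\cO(D)|_T)$ and
$\delta(D\cap T)$, which agree by Lemma \ref{lmPic}.

2. We may assume that all the $L_j$ are very ample. Take general members $D_j$. Their
partial intersections are transversal to the center, so their inverse images are
blow-ups of them. Now apply assertion 1 repeatedly, and then Lemma \ref{lmnode}.1.

3. We use induction on $r$, the case $r=0$ being trivial. After twisting
$\mathcal E$, we may assume that $L_1=\cO(1)$. Since $H^i(k)$ is killed by $2$, we may
further twist $\mathcal E$ and $L_1$ by an even power of an ample bundle on $X$. So we
may assume that the sections of $\mathcal E$ generate its $1$-jets. The zero scheme $Z$
of a general section is then smooth of codimension $r+1$, or empty.

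Write this section locally as $(f_0,\dots,f_r)$. The corresponding divisor
$D\in|L_1|$ is $\sum f_jT_j=0$, and it is smooth. Its blow-up along
$\P(\mathcal E|_Z)$ is a bundle of hyperplanes in the pull-back of $P$ to the blow-up
$X'$ of $X$ along $Z$. By assertions 1 and 2 and the induction hypothesis,
$(L_1,\dots,L_r)_P=\delta(X')=\delta(X)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prvan}]
Since $H^i(k)\to H^i(k(u))$ is injective, we may assume that $k$ is infinite. If
$n=0$, then $X$ is a divisor in $\P^1$. The homomorphism $\varphi_{\P^1}$ is zero
because $\delta(\P^0)=0$.

Let $n\ge1$. The exchange of factors acts on the blow-up of $X\times X$ along the
diagonal, and its fixed locus is the exceptional divisor $E=\P(\Omega^1_X)$. The
quotient $S$ is therefore a smooth projective variety of dimension $2n$, and the
quotient map is a double cover branched along a copy of $E$. Thus
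$\cO_S(E)=L^{-2}$ for a line bundle $L$ whose pull-back to the blow-up is $\cO(-E)$. In
particular $L$ has degree $1$ on the fibers of $E\to X$. By Lemma \ref{lmmult},
$$\delta(X)=(L,\dots,L)_E=(L^{-2},L,\dots,L)_S=0.\qedhere$$
\end{proof}

\section{The total Stiefel-Whitney class}\label{sall}

\begin{lm}\label{lmtw}
Let $Z$ be a variety with $\Delta(Z)=1$, and let $j\in\Z$. Then
$$\bar c([Z](j))\,\bar c([Z](j-1))=(1+c_\ell)^{e(Z)}.$$
If $\dim Z$ is odd, each of the two factors equals $(1+c_\ell)^{e(Z)/2}$.
\end{lm}

\begin{proof}
By (\ref{eqtw}), $\bar c(W(j))$ depends only on $\bar c(W)$, the rank of $W$ and the
parity of $j$. If $\dim Z$ is odd, we may thus replace $[Z]$ by
$\frac12e(Z)(1+\Q_\ell(1))$, and the assertions are clear.

If $\dim Z=2m$, then (\ref{eqw}) gives
$$\bar c([Z](m))=\sw(Z)^2=\hw(\hat x(Z))^2(1+c_\ell)^{2a(Z)}.$$
So we may replace $[Z](m)$ by an integral combination, of rank $e(Z)$, of
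$\Q_\ell(1)$ and of characters of order at most $2$. It remains to check that
$\bar c(L)\bar c(L(1))=1+c_\ell$ for each such character $L$. This is clear for
$\Q_\ell(1)$. For the character with class $\{u\}$, we have $\bar c_1=\rho\{u\}$, and
(\ref{eqrel}) gives $(1+\rho\{u\})(1+\rho\{u\}+c_\ell)=1+c_\ell$.
\end{proof}

\begin{thm}\label{thmall}
Let $X$ be a proper smooth scheme of pure dimension $n$ over $k$. If $X$ is projective,
or if $k$ has characteristic $0$, then $\Delta(X)=1$.
\end{thm}

\begin{proof}
We use induction on $n$, over all fields of the given characteristic. In positive
characteristic, all varieties and degenerations below are projective. Lemma \ref{lmtw}
applies to those of dimension $<n$.

We first show that a double point degeneration satisfies
\begin{equation}
\Delta(X)=\Delta(A)\Delta(B).
\label{eqD}
\end{equation}
By Proposition \ref{prdeg}, $e(X)=e(A)+e(B)-2e(D)$. If $n$ is odd, the same proposition
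and Lemma \ref{lmtw} give
$\bar c([X])=\bar c([A])\bar c([B])(1+c_\ell)^{-e(D)}$, and (\ref{eqD}) follows. If
$n=2m$, then $[D](m-1)$ is the dual of $[D](m)$. Hence
$$\sw(X)=\sw(A)\sw(B)\,\bar c([D](m))^{-1}=\sw(A)\sw(B)(1+c_\ell)^{-e(D)/2}.$$
Proposition \ref{prdeg}.2 gives $x(X)=x(A)+x(B)$ and $a(X)=a(A)+a(B)-e(D)/2$, and
(\ref{eqD}) follows again.

Next let $P\to Z$ be a projective bundle as in Lemma \ref{lmPQ}, with $r\ge1$ and
$\dim P=n$. We show that $\Delta(P)=1$. Put $e=e(Z)$, so that $e(P)=(r+1)e$. For odd
$n$, the assertion is immediate from Lemma \ref{lmtw}. Let $n=2m$. If $r$ is odd, then
$[P](m)=W+W^\vee$ with $W=\sum_{j<r/2}[Z](m-j)$. Hence
$\sw(P)=(1+c_\ell)^{(r+1)e/4}$, while $x(P)=0$ and $a(P)=(r+1)e/4$.

If $r=2s$, put $v=[Z](m-s)$. Then $\sw(P)=\sw(Z)\prod_{j=1}^s\bar c(v(j))$ and
$\bar c(v)=\sw(Z)^2$. Pairing consecutive twists, we find for even $s$ that
$$\sw(P)=\sw(Z)(1+c_\ell)^{se/2},\quad x(P)=x(Z),\quad a(P)=a(Z)+\tfrac{se}2,$$
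and for odd $s$ that
\begin{gather*}
\sw(P)=\sw(Z)^{-1}(1+c_\ell)^{(s+1)e/2},\\
x(P)=-x(Z),\qquad a(P)=-a(Z)+\tfrac{(s+1)e}2.
\end{gather*}
So $\Delta(P)=1$ in every case. In particular $\Delta(\P^n)=1$, the case $n=0$ being
trivial. By Lemma \ref{lmPQ}.2, the defect of a smooth quadric is $1$ too.

Suppose that some projective variety of dimension $n$ has $\Delta\ne1$. Let $i>0$ be
the least degree in which the defect of such a variety has a non-zero term, and let
$\delta(X)$ be the term of degree $i$ of $\Delta(X)$. By the above, $\delta$ satisfies
(D) and (P). This contradicts Proposition \ref{prvan}.

Finally, let $X$ be proper and $k$ of characteristic $0$. By Chow's lemma and
Hironaka's principalization theorem, $X$ becomes projective after a sequence of
blow-ups with smooth centers. By (\ref{eqD}) for the deformation to the normal cone,
these blow-ups do not change $\Delta$.
\end{proof}

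\section{Proper varieties in positive characteristic}\label{sp}

In this section, $k$ has characteristic $p>2$, and $X$ is a variety of dimension $n=2m$
which need not be projective. We have $c_\ell=0$, and $4=0$ in $W(k)$.

\begin{pr}\label{prl}
The terms of degree $\le2$ of $\sw(X)$ are independent of $\ell\ne p$.
\end{pr}

\begin{proof}
We may assume that $X$ is the generic fiber of a proper smooth family over a smooth
connected $\F_p$-scheme, with fundamental group $\Pi$. We use the following theorem of
Drinfeld \cite[Theorem 1.4.1 and \S3]{Dr}. There is a pro-semisimple group $G$ over
$\bar\Q$, with $\pi_0(G)=\Pi$ and with simply connected neutral component. For each
finite place $\lambda\nmid p$ of $\bar\Q$ there is a continuous section
$\Pi\to G(\bar\Q_\lambda)$. It identifies the representations of $G$ with the
semisimple $\lambda$-adic representations of $\Pi$ whose irreducible constituents have
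determinants of finite order. The characteristic polynomials of Frobenius elements in a
representation of $G$ lie in $\bar\Q[T]$ and do not depend on $\lambda$.

Let $V_\lambda$ be one of $H^n$ and $H^i\oplus H^{2n-i}$, with coefficients in
$\bar\Q_\lambda$. Its Frobenius polynomials are rational and independent of $\lambda$
\cite[3.3.9]{De}. Fix one $\lambda$. As in Lemma \ref{lmR}, write
\begin{equation}
[V_\lambda]=\textstyle\sum_h[U_h]+\sum_j([W_j]+[W_j^\vee]),
\label{eqdec}
\end{equation}
with $U_h$ irreducible orthogonal and $W_j$ irreducible. By \cite[1.3.4]{De}, we have
$W_j=W_j'\otimes\alpha_j^{\deg}$ with $\det W'_j$ of finite order. Here $\alpha_j$ is
algebraic, because the Frobenius eigenvalues are. The $U_h$ and $W'_j$ are
representations of $G$, so the right side of (\ref{eqdec}) can be formed at any other
place $\lambda'\nmid p$. It has the same Frobenius eigenvalues as $V_{\lambda'}$. Hence
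the $\alpha_j$ are units at $\lambda'$, and (\ref{eqdec}) holds at $\lambda'$ by the
Chebotarev theorem.

Since $H^2(\widehat\Z,\Z/2)=0$, we have $\bar c_1(W_j)=\bar c_1(\det W'_j)$. The
characters $\det W'_j$ and $\det U_h$ factor through $\pi_0(G)$, so they do not depend
on $\lambda$. Finally, pull back the Clifford double cover along $G\to O(U_h)$. The
resulting extension splits uniquely over the neutral component of $G$. Hence it comes
from an extension of $\pi_0(G)=\Pi$ by $\Z/2$, whose class is $\sw_2(U_h)$ for every
$\lambda$.
\end{proof}

\subsection{}
We now take $\ell=2$. The advantage of this prime is that $\sw_2$ can be read off from
a lattice, without using the quadratic form. Put $\Lambda=\Z/2^8$. The groups
$K_2(\Z_2)/2$ and $K_2(\Lambda)$ have order $2$ and are generated by the symbol
$\{-1,-1\}$ \cite{DS}. Let $\kappa\in H^2(SL(\Lambda),\Z/2)$ be the class of the
universal central extension. A $\Z_2$-lattice $L$ on which a profinite group $\Gamma$
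acts continuously, with trivial determinant, has a class
$\kappa(L)\in H^2(\Gamma,\Z/2)$.

\begin{lm}\label{lmmeta}
Let $L,L'$ be two such lattices. Let $V,V'$ be orthogonal representations of $\Gamma$
over $\Q_2$ with $[V]-[V']=[L\otimes\Q_2]-[L'\otimes\Q_2]$. Then
$\sw_2([V]-[V'])=\kappa(L)-\kappa(L')$.
\end{lm}

\begin{proof}
Replacing $\Gamma$ by its image, we may assume that it is a compact $2$-adic Lie group.
An extension of $\Gamma$ by $\Z/2$ is then such a group too, so its subgroups of finite
index are open. It therefore suffices to prove the equality with $\Gamma$ regarded as a
discrete group.

A $\Q_2$-representation $W$ defines a vector bundle on $B\Gamma\times\Spec\Q_2$. As in
\cite{Gr}, it has mod $2$ Chern classes $C_i(W)$ in
$H^*(\Gamma,\Z/2)\otimes H^*(\Q_2)$. The group $H^2(\Q_2)$ has order $2$ and is
generated by $\rho^2$. Write the component of bidegree $(2,2)$ of $C_2(W)$ as
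$\mu(W)\rho^2$.

Suppose that $W$ is orthogonal. The cohomology of $BO_N$ over $\Q_2$ is
$H^*(\Q_2)[w_1,\dots,w_N]$. It embeds in that of $B\mu_2^N$, with
$\sum w_i=\prod(1+y_i)$ \cite{Ja}. The total Chern class restricts to
$\prod(1+y_i^2+\rho y_i)$. Hence
$$C_2=w_2^2+\rho\Sq^1w_2+\rho^2w_2.$$
Write $w_2(W)=\sw_2(W)+\sum\alpha_j\beta_j+\beta$, with
$\alpha_j\in H^1(\Gamma,\Z/2)$, $\beta_j\in H^1(\Q_2)$ and $\beta\in H^2(\Q_2)$. The
components of bidegree $(2,2)$ of the three terms of $C_2$ are
$\sum\alpha_j^2\beta_j^2$, $\sum\alpha_j^2\rho\beta_j$ and $\sw_2(W)\rho^2$. The first
two cancel, so $\mu(W)=\sw_2(W)$.

The restriction of $\mu$ to $SL(\Z_2)$ lies in
$H^2(SL(\Z_2),\Z/2)={\rm Hom}(K_2(\Z_2),\Z/2)$, a group of order $2$. It is non-zero,
since it equals $\sw_2$ on the diagonal subgroup of $SO_3$. So it is the pull-back of
$\kappa$. Finally, $C_1$ vanishes on $L$, $L'$ and $[V]-[V']$, and $\sw_1$ vanishes on
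$[V]-[V']$. The Whitney formulas give
$$\sw_2([V]-[V'])=\mu(V)-\mu(V')=\mu(L)-\mu(L').\qedhere$$
\end{proof}

\subsection{}
Assume that $k$ is perfect. A dualizable object $M$ of the motivic stable homotopy
category $SH(k)$ has an Euler characteristic $\chi(M)$, the trace of its identity. It
lies in ${\rm End}(\mathbf 1)$, which is $GW(k)$ by Morel's theorem \cite{Mo}. Put
$$M(X)=(\Sigma^\infty X_+)^\vee\otimes(\P^1,\infty)^{\otimes m}.$$

\begin{lm}\label{lmLR}
We have $\chi(M(X))=q(X)$.
\end{lm}

\begin{proof}
Since $\chi(\P^1,\infty)=\la-1\ra$, we must show that $\chi(\Sigma^\infty X_+)$ is the
class of the Hodge cohomology of $X$, which has rank $e(X)$ and Witt class $b(X)$. For
projective $X$ this is the theorem of Levine and Raksit \cite[Theorem 1.3]{LR}. Their
proof combines three facts about the Euler class of $T_X$ in hermitian $K$-theory.

(a) Its motivic direct image to $\Spec k$ is $\chi(\Sigma^\infty X_+)$.

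(b) It is the Koszul form on $\bigoplus\Omega^j_X[j]$, so its direct image by Serre
duality is the class of the Hodge cohomology.

(c) The two direct image maps agree for smooth projective schemes.

Fact (a) holds for proper $X$ by \cite[Theorem 4.6.1]{DJK}, and (b) does not use
projectivity. So it suffices to compare the two direct images of the Euler class, and we
may assume that $n>0$. This class comes from the twisted stable cohomotopy group
$[\mathbf 1_X,{\rm Th}(T_X)]$. By purity, a point of codimension $c$ contributes to the
coniveau filtration of this group through $[S^{2c,c},S^{2n,n}]$, computed over its
residue field. This vanishes for $c<n$ by Morel's connectivity theorem. Hence the Euler
class is a sum of classes supported at closed points.

On classes supported at a closed point $y$, both direct images are invariant under
\'etale excision. As $k$ is perfect, a neighborhood of $y$ has an \'etale map to $\P^n$
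inducing an isomorphism on the residue field at $y$. We conclude by (c) for $\P^n$.
\end{proof}

\subsection{}\label{ssR}
To pass from $\chi(M(X))$ to lattices, we need a ring spectrum with finite homotopy
groups. Let $\mathbf S$ be the sphere spectrum and $\theta\in\pi_1\mathbf S$ the Hopf
map. By Burklund's theorem \cite[Theorem 1.2]{Bu}, $\mathbf S/2^8$ is an $E_4$-ring. Its
truncation $\cR=\tau_{\le2}(\mathbf S/2^8)$ is then an $E_\infty$-ring
\cite[Corollary 5.1.1.7]{Lu}. We have $\pi_0\cR=\Lambda$. The group $\pi_1\cR=\Z/2$ is
generated by $\theta$, and $\theta^2\ne0$ in $\pi_2\cR=(\Z/2)^2$.

The map $K_j(\cR)\to K_j(\Lambda)$ is bijective for $j\le1$ and surjective for $j=2$. We
claim that it is bijective for $j=2$ also. For a connective ring spectrum $E$, the group
$\pi_2$ of the fiber of $K(E)\to K(\pi_0E)$ is naturally $HH_0(\pi_0E,\pi_1E)$
\cite[Proposition 1.2]{Wa}. The map $\mathbf S\to\cR$ induces an isomorphism on this
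group. So the kernel of $K_2(\cR)\to K_2(\Lambda)$ is the image of the kernel of
$K_2(\mathbf S)\to K_2(\Z)$. The latter kernel is zero, because $K_2(\mathbf S)$ has
order $2$ \cite{Ro}.

The Euler characteristic of perfect $\cR$-modules extends to a map of spectra
$\tr\colon K(\cR)\to THH(\cR)\to\cR$; see \cite{HSS}. Its composite with the unit
$\mathbf S\to K(\cR)$ is the unit of $\cR$. Hence $\tr$ sends $-1\in K_1(\cR)$ to
$\theta$, and the generator of $K_2(\cR)$ to $\theta^2$. In particular, it is injective
on $\{\pm1\}\subset K_1(\cR)$ and split injective on $K_2(\cR)$.

\begin{thm}\label{thmproper}
Let $X$ be a proper smooth scheme of pure even dimension over a field of characteristic
$p>2$. Then the terms of degrees $1$ and $2$ of $\Delta(X)$ vanish.
\end{thm}

\begin{proof}
By Proposition \ref{prl}, we may take $\ell=2$. We may also assume that $k$ is the
perfect closure of a finitely generated field. The trace forms $\la1\ra$ and
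$\la2\ra+\la2a\ra$ generate $GW(k)$. So there are finite \'etale $k$-schemes $Y$ and
$Y'$ with $q(X)=q(Y)-q(Y')$. By Theorem \ref{thmall} in dimension $0$,
$$\sw([Y]-[Y'])=w\bigl((-1)^mb(X)-e(X)\bigr)=w(x(X)-4a(X))=w(x(X)).$$
It thus suffices to show that $\sw_1$ and $\sw_2$ vanish on $v=[X](m)-[Y]+[Y']$.

For a spectrum $E$ with homotopy groups in degrees $0,1,2$, let $E^0(k)$ be the
cohomology in degree $0$ of the constant \'etale sheaf $E$ on $\Spec k$. The descent
spectral sequence attaches to $y\in E^0(k)$ successive invariants
$y_j\in H^j(\Gamma_k,\pi_jE)$, for $j=0,1,2$, each defined when the previous ones
vanish. They are natural in $E$. There is no indeterminacy, since the classes in
$H^0(\Gamma_k,\pi_*E)$ are constant and hence are permanent cycles.

Bachmann's rigidity theorem \cite{Ba} identifies the $2$-complete \'etale motivic
spectra with the $2$-complete hypersheaves of spectra on the small \'etale site,
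compatibly with pull-back and hence with direct image. After tensoring with $\cR$, we
obtain a symmetric monoidal functor from $SH(k)$ to hypersheaves of $\cR$-modules. Let
$N(X)$ be the image of $M(X)$. Then
\begin{equation}
N(X)\otimes_\cR\Lambda=R\Gamma(X_{\bar k},\Lambda)(m)[2m].
\label{eqN}
\end{equation}
The stalk of a dualizable sheaf of $\cR$-modules is perfect, hence compact. So the
identity of the stalk extends, over a finite extension of $k$, to an isomorphism from a
constant sheaf. In other words, the sheaf of spaces of dualizable modules is the constant
sheaf on the space of perfect $\cR$-modules. Consequently $N(X)$ has a class in
$(\tau_{\le2}K(\cR))^0(k)$, and $\tr$ sends this class to the Euler characteristic of
$N(X)$ in $\cR^0(k)$. The same holds for $Y$ and $Y'$. By Lemma \ref{lmLR}, the class
$$y=[N(X)]-[N(Y)]+[N(Y')]$$
satisfies $\tr(y)=0$.

By \ref{ssR}, we may compute $y$ in $(\tau_{\le2}K(\Lambda))^0(k)$, where classes are
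additive in distinguished triangles. We use (\ref{eqN}) and filter
$R\Gamma(X_{\bar k},\Z_2(m))$ by its cohomology groups and their torsion subgroups.
Every finite $\Gamma_k$-module of $2$-power order is a quotient of a lattice by a
sublattice. We thus find $\Z_2$-lattices $L,L'$ with continuous action such that
$$y=[L\otimes\Lambda]-[L'\otimes\Lambda],\qquad v=[L\otimes\Q_2]-[L'\otimes\Q_2].$$

Since $v$ has rank $0$, we have $y_0=0$. The invariant $y_1$ is the reduction of
$\det v$ modulo $2^8$, and $\det v$ has values in $\{\pm1\}$. As $\tr$ is injective on
$\{\pm1\}$, we get $\det v=1$ and $y_1=0$. Adding $(\det L)^{-1}$ to both lattices, we
may assume that their determinants are trivial. Then $y_2=\kappa(L)-\kappa(L')$. This
class vanishes, because $\tr$ is split injective on $K_2(\cR)$. Lemma \ref{lmmeta} now
gives $\sw_2(v)=0$.
\end{proof}

Theorems \ref{thmall} and \ref{thmproper}, together with Lemma \ref{lmeq}, prove the
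theorem of the introduction.

\section{Examples}\label{sex}

\subsection{Hypersurfaces}
Let $X\subset\P^{n+1}_k$ be a smooth hypersurface of dimension $n=2m$, defined by a form
$f$ of degree $d>1$. Put
$$h=\sum_{p<m,\ m-p\ {\rm odd}}\dim H^{n-p}(X,\Omega^p_X).$$
The integers $h$ and $\sigma=\sigma(X)$ depend only on $n$ and $d$, and
$a(X)=h+\lceil m/2\rceil$ \cite[Expos\'e XI]{SGA7}. Since
$[X](m)=[V]+\sum_{j=1}^m(\Q_\ell(j)+\Q_\ell(-j))$, Theorem \ref{thmall} gives
\begin{equation}
\sw(V)=w\bigl((-1)^m(b(X)-\sigma)\bigr)\,(1+c_\ell)^h.
\label{eqhyp}
\end{equation}
The term of degree $1$ is the character $\{\varepsilon(n,d)\disc_d(f)\}$ of \cite{S2}. By
(\ref{eqw}), we may therefore write, with $x=x(X)$,
$$\sw(V)=\hw(\hat x)\,\bigl(1+\{2,\disc_d(f)\}\bigr)\,(1+c_\ell)^h.$$

Suppose that $n\ge2$ and that $d$ is invertible in $k$. Let $J$ be the quotient of
$k[T_0,\dots,T_{n+1}]$ by the partial derivatives of $f$. Write
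$\partial f/\partial T_i=\sum_jg_{ij}T_j$. The socle of $J$ is generated by
$\det(g_{ij})$, and the rule $yz=B_f(y,z)\det(g_{ij})$ defines a non-degenerate form
$B_f$ on the part of $J$ of degree $(m+1)(d-2)$. By \cite{LPS}, we have
$b(X)=\la d\ra-\la d\ra B_f$. So (\ref{eqhyp}) gives all the classes $\sw_i(V)$ by linear
algebra on the coefficients of $f$.

\subsection{Cubic surfaces}
Let $n=2$ and $d=3$, in characteristic $\ne2,3$. Then $\sigma=-5$, $h=0$, and $B_f$ has
rank $6$. Thus $\hat x=\la3\ra B_f-\la3\ra-5\la1\ra$. Using $\{-2,3\}=0$, we obtain
$$\sw(V)=(1+\{3\})\,\hw(\la6\ra B_f)$$
for the representation $V$ spanned by the $27$ lines.

\subsection{Quartic surfaces}
Let $n=2$ and $d=4$. Then $\sigma=-16$, $h=1$, and $B_f$ has rank $19$. Thus
$\hat x=B_f-18\la1\ra-\la-1\ra$ and
$$\sw(V)=(1+c_\ell)\,(1+\{-2\})^{-1}\,\hw(\la2\ra B_f).$$

\end{document}
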